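# Weakly $n$-harmonic maps and solutions of $H$-systems are regular in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u\in W^{1,n}$ be a map on an $n$-dimensional Riemannian manifold that solves $-\operatorname{div}(|du|^{n-2}du)=f$. Suppose that $|f|\le\Lambda|du|^n$ and that $f$ is orthogonal to the partial derivatives of $u$. We prove that $u$ is of class $C^{1,\sigma}$. In particular, weakly $n$-harmonic maps into an arbitrary closed manifold are $C^{1,\sigma}$, and so are weak solutions of the $n$-dimensional $H$-system with bounded measurable $H$. This extends the two-dimensional theorems of Hélein and Rivière on these equations to all dimensions.

## 1. Introduction

He and Jiang [HJ] proved that $W^{1,n}$ solutions of $|\Delta u|\le C|\nabla u|^2$ are Hölder continuous when $n\ge3$. They call a system *most critical* when its right-hand side is merely integrable. In that case regularity can fail [Fr], and it has to come from the structure of the nonlinearity. The basic most critical second-order systems in dimension $n$ are the conformally invariant ones: the $n$-harmonic map system and the $H$-system. Whether their weak solutions are continuous for $n\ge3$ is a long-standing problem; see the survey [SS]. We solve it.

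**Theorem 1.** *Let $n\ge2$, and let $M$ be an $n$-manifold without boundary with a locally Lipschitz Riemannian metric $g$. Let $u\in W^{1,n}_{\rm loc}(M,\mathbb R^m)$ be a distributional solution of*
$$-\operatorname{div}_g\big(|du|_g^{n-2}du\big)=f,$$
*where $f$ is measurable and, for some constant $\Lambda$,*
$$|f|\le\Lambda|du|_g^n,\qquad f\cdot\partial_iu=0\quad(i=1,\dots,n)\qquad\text{a.e.}\tag{1.1}$$
*Then $u\in C^{1,\sigma}_{\rm loc}(M,\mathbb R^m)$ for some $\sigma=\sigma(n,m)>0$.*

Theorem 6.1 gives the corresponding $\varepsilon$-regularity estimate.

**Corollary 2.** *Let $N\subset\mathbb R^m$ be any compact $C^2$ submanifold without boundary. Every weakly $n$-harmonic map $u\in W^{1,n}(M^n,N)$ is of class $C^{1,\sigma}_{\rm loc}$.*

**Corollary 3.** *Let $\Omega\subset\mathbb R^n$ be open and let $H$ be a bounded Borel function. Every weak solution $u\in W^{1,n}(\Omega,\mathbb R^{n+1})$ of*
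$$-\operatorname{div}(|\nabla u|^{n-2}\nabla u)=H(x,u)\,\partial_1u\times\dots\times\partial_nu$$
*is of class $C^{1,\sigma}_{\rm loc}$.*

Both corollaries are immediate. For an $n$-harmonic map, $f=|du|^{n-2}g^{ij}\mathrm{II}_u(\partial_iu,\partial_ju)$, where $\mathrm{II}$ is the second fundamental form. This vector is normal to $N$, while $\partial_iu$ is tangent. For the $H$-system, a cross product is orthogonal to its factors.

Theorem 1 also covers the Euler–Lagrange system of $\int\frac1n|du|^n+u^*\omega$ for any $C^1$ $n$-form $\omega$ on $N$. Indeed, the additional term $d\omega(\,\cdot\,,\partial_1u,\dots,\partial_nu)$ annihilates each $\partial_iu$.

### Previous results

For $n=2$, regularity of weakly harmonic maps is due to Hélein [He]. Rivière [R1] treated $C^2$ targets and bounded $H$, as a consequence of his theorem on systems with antisymmetric potentials.

For $n\ge3$, continuity of $n$-harmonic maps was known under additional hypotheses, notably:

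- for minimizers (Hardt–Lin [HL]);
- for maps with isolated singularities (Duzaar–Fuchs [DF]);
- for round spheres and homogeneous targets (Fuchs [Fu], Strzelecki [St], Takeuchi [Ta], Mou–Yang [MY], Toro–Wang [TW]);
- for $u\in W^{n/2,2}$ with $n$ even (Miśkiewicz–Petraszczuk–Strzelecki [MPS]);
- for $\nabla u$ in the Lorentz space $L^{(n,2)}$ (Martino–Schikorra [MS1]).

For $H$-systems, continuity was known for constant $H$ or conformal $u$ (Mou–Yang), and under a decay condition on $\nabla H$ (Wang). For continuous or Lipschitz $H$, it was known for bounded solutions (Duzaar–Fuchs; Fusco–Kristensen–Leone–Verde), under extra integrability or differentiability [MS1, MPS], and for solutions of bounded distortion (Kolasiński [Ko]). The paper [Ko], of October 2026, gives an account of these results and records that the problem was open even for bounded Lipschitz $H$.

Rivière [R2] asked whether an antisymmetric $L^n$ potential forces continuity for the $n$-Laplacian. Martino–Schikorra [MS2] and Schlagenhauf [Sc] recently showed that it does not. The discontinuous solution in [MS2, Theorem 1.2] has a potential bounded by $C|\nabla u|$. Thus, for $n\ge3$, the orthogonality in (1.1) can be neither dropped nor replaced by antisymmetry.

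### Outline of the proof

Call a ball *bad* if a scale-invariant Morrey norm $A$ of $\nabla u$ fails to decay on it. We show that there are no small bad balls.

1. We test the equation with a unit vector field obtained by solving an ODE in the scale variable (§3). This gives $\sum A(Q_i)^s\le C\int|\nabla u|^n$ for disjoint bad balls $Q_i$, with $s=n-\frac43$. The essential point is that $s$ is smaller than the homogeneity $n-1$ of the operator.
2. The supremum $P$ of these sums then replaces the energy. We estimate $f$ in terms of $P$, and prove a Pohozaev identity away from the places where $P$ concentrates (§4).
3. Along blow-up sequences with bounded $P$, the right-hand sides converge to sums of Dirac masses. Consider an extremal Dirac mass and split off a fraction $\tau$ of $P$. Since $s<n-1$, this lowers the flux by at least $c\tau$. The Pohozaev identity allows a loss of only $o(\tau)$. So there are no Dirac masses (§5), and hence no bad balls (§6).

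Lemma 2.1 uses Lewis's method for very weak solutions [Le]. Section 5 uses the strict subadditivity idea of Lions [Li]. The use of a Pohozaev identity on necks goes back to Sacks–Uhlenbeck [SU]; see also [DF].

## 2. Setting and harmonic approximation

Constants $C,c,\varepsilon_i$ are positive and depend only on $n$ and $m$. Balls are open, $B_r=B(0,r)$, and $tB$ is the concentric dilate of $B$. We write $\langle v\rangle_B$ for the mean of $v$ over $B$, and $\mathcal M$ for the Hardy–Littlewood maximal operator.

Let $U\subset\mathbb R^n$ be a ball. Let $\gamma$ be an $L$-Lipschitz field of symmetric matrices on $U$ with $\frac12I\le\gamma\le2I$. For $\xi=(\xi_1,\dots,\xi_n)\in\mathbb R^{m\times n}$ put
$$W(x,\xi)=\tfrac1n\big(\gamma^{ij}(x)\,\xi_i\cdot\xi_j\big)^{n/2},\qquad G(x,\xi)=\partial_\xi W(x,\xi).$$
Then $W$ is convex in $\xi$, and
$$|G|\le C|\xi|^{n-1},\qquad G:\xi=nW,\qquad (G(x,\xi)-G(x,\xi')):(\xi-\xi')\ge c|\xi-\xi'|^n.$$

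For $\Lambda>0$, a **$(\Lambda,L)$-solution** is a map $u\in W^{1,n}(U,\mathbb R^m)$ such that
$$-\operatorname{div}G(x,\nabla u)=f,\qquad |f|\le\Lambda|\nabla u|^n,\qquad f\cdot\partial_iu=0.$$
We abbreviate $G=G(x,\nabla u)$ and denote its columns by $G_j$. By mollification, the equation can be tested with any compactly supported map in $W^{1,n}\cap L^\infty$.

We use three classical facts. In them, $G_0$ corresponds to a constant matrix $\gamma$, and $h$ is called *$G_0$-harmonic* if $\operatorname{div}G_0(\nabla h)=0$.

**(F1)** (Uhlenbeck [Uh].) If $h\in W^{1,n}(B_{1/2})$ is $G_0$-harmonic, then $\|\nabla h\|_{C^{0,\beta}(B_{1/4})}\le C\|\nabla h\|_{L^n(B_{1/2})}$ for some $\beta=\beta(n,m)\in(0,1)$.

**(F2)** (Higher integrability up to the boundary [Gi, Ch. 6].) There is $n_1=n_1(n,m)>n$ with the following property. If $\frac12\le\rho\le1$ and $h\in\bar v+W_0^{1,n}(B_\rho)$ is $G_0$-harmonic, then $\|\nabla h\|_{L^{n_1}(B_\rho)}\le C\|\nabla\bar v\|_{L^{n+1/2}(B_\rho)}$.

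**(F3)** (Lipschitz truncation [AF, DMS].) Let $w\in W^{1,n}_0(B)$ be extended by zero, and let $\lambda>0$. There is a $C\lambda$-Lipschitz map $w_\lambda$ that vanishes outside $B$ and equals $w$ a.e. on $\{\mathcal M|\nabla w|\le\lambda\}$.

**Lemma 2.1.** *There are $p\in(n-\frac12,n)$ and $\beta_0>0$, depending only on $n,m$, with the following property. Let $\ell>n$ be the exponent dual to $p/(n-1)$. Suppose that $v\in W^{1,n}(B_1)$, $\|\nabla v\|_{L^p}\le1$, $0\le\varepsilon\le1$, and*
$$\Big|\int G_0(\nabla v):\nabla\varphi\Big|\le\varepsilon\|\nabla\varphi\|_{L^\ell}\qquad\text{for all }\varphi\in W_0^{1,\ell}(B_1).$$
*Then there is a $G_0$-harmonic map $h$ on $B_{1/2}$ with $\|\nabla h\|_{L^n(B_{1/2})}\le C$ and $\|\nabla v-\nabla h\|_{L^p(B_{1/2})}\le C\varepsilon^{\beta_0}$.*

*Proof.* Write $p=n-\kappa$ with $0<\kappa<\frac12$, so that $\ell=p/(1-\kappa)$. The constants below do not depend on $\kappa$. By Hahn–Banach, $\operatorname{div}G_0(\nabla v)=\operatorname{div}F$ with $\|F\|_{p/(n-1)}\le\varepsilon$.

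Choose $\rho\in(\frac12,1)$ so that the trace of $v$ on $\partial B_\rho$ has tangential gradient bounded by $C$ in $L^{n-1/2}$. For $t=n+\frac12$ we have the Sobolev embedding $W^{1,n-1/2}(\partial B_\rho)\subset W^{1-1/t,t}(\partial B_\rho)$. So the trace has an extension $\bar v$ with $\|\nabla\bar v\|_{L^t(B_\rho)}\le C$. Let $h\in v+W^{1,n}_0(B_\rho)$ be $G_0$-harmonic. By (F2), $\|\nabla h\|_{L^{n_1}(B_\rho)}\le C$.

Put $w=v-h$, extended by zero, and $\mu=\mathcal M|\nabla w|$. Then $\|\mu\|_p\le C$. Testing the difference of the two equations with $w_\lambda$ gives
$$\int_{\{\mu\le\lambda\}}|\nabla w|^n\le C\lambda\int_{B_\rho\cap\{\mu>\lambda\}}(\mu^{n-1}+|\nabla h|^{n-1})+C\int_{B_\rho}|F|\min(\mu,\lambda).$$
Fix $\lambda_0\ge1$. Set $\omega(t)=\min(1,\lambda_0/t)^\kappa$ and $\phi(t)=t^n\omega(t)$, and let
$$X=\int_{\mathbb R^n}\phi(\mu)<\infty,\qquad Y=\int|\nabla w|^n\omega(\mu).$$
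Multiply the inequality by $\kappa\lambda_0^\kappa\lambda^{-1-\kappa}$ and integrate over $\lambda>\lambda_0$. Fubini's theorem, followed by the inequalities of Young and Hölder, gives
$$\begin{aligned}Y&\le C\kappa\int_{B_\rho\cap\{\mu>\lambda_0\}}\mu\,\omega(\mu)(\mu^{n-1}+|\nabla h|^{n-1})+C\lambda_0^\kappa\int_{B_\rho}|F|\mu^{1-\kappa}\\&\le C\kappa X+C\lambda_0^{-(1-n/n_1)}+C\lambda_0^\kappa\varepsilon.\end{aligned}\tag{2.1}$$

We claim that $X\le CY$. The function $\phi(t)/t^{3/2}$ is nondecreasing, and $t\phi'\le n\phi$. Integrating the weak-type bound $|\{\mu>t\}|\le Ct^{-1}\int_{\{|\nabla w|>t/2\}}|\nabla w|$ against $\phi'(t)\,dt$ therefore gives $X\le C\int\phi(|\nabla w|)$. For $0<\eta<1$, by distinguishing whether $|\nabla w|\le\eta\mu$ or not, we get
$$\phi(|\nabla w|)\le\eta\,\phi(\mu)+\eta^{-1}|\nabla w|^n\omega(\mu).$$
A small $\eta$ proves the claim.

Now fix $\kappa$ so small that the term $C\kappa X$ in (2.1) can be absorbed. Take $\lambda_0=1/\varepsilon$, or let $\lambda_0\to\infty$ if $\varepsilon=0$. Then $X\le C\varepsilon^c$. Splitting at $\mu=\lambda_0$ gives $\int_{B_1}\mu^p\le CX^{p/n}+X$, which finishes the proof. ∎

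Fix these $p$ and $\ell$, and decrease $\beta$ so that $\beta\le\beta_0$. For a solution $u$, a ball $B\subset U$ of radius $r$, and an open set $V\subset U$, define
$$a(B)=\Big(r^{p-n}\int_B|\nabla u|^p\Big)^{1/p},\qquad A(V)=\sup_{B\subset V}a(B),\qquad E(V)=\int_V|\nabla u|^n,$$
$$D(B)=\sup\Big\{\Big|\int f\cdot\varphi\Big|:\ \varphi\in W_0^{1,\ell}(B),\ r^{1-n/\ell}\|\nabla\varphi\|_{L^\ell}\le1\Big\}.$$
The test functions in the definition of $D$ satisfy $\|\varphi\|_\infty\le C$, because $\ell>n$. By Hölder's inequality, $A(V)^n\le CE(V)$.

**Scaling.** The map $u(x_0+r\,\cdot)/\lambda$ is a $(\lambda\Lambda,rL)$-solution. The quantities $a,A,D,E$ are invariant under rescaling of the domain. They are homogeneous in $u$ of degrees $1,1,n-1,n$.

**Corollary 2.2.** *Let $B=B(x_0,r)\subset U$, let $\lambda>0$ satisfy $\lambda\ge a(B)$, and put $\varepsilon=\lambda^{1-n}D(B)+Lr$. There is a $G(x_0,\cdot)$-harmonic map $h$ on $\frac14B$ with*
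$$r\|\nabla h\|_\infty+r^{1+\beta}[\nabla h]_{C^{0,\beta}}\le C\lambda,\qquad \Big(r^{p-n}\int_{\frac14B}|\nabla u-\nabla h|^p\Big)^{1/p}\le C\lambda\varepsilon^\beta.$$
*In particular,*
$$a(tB)\le C_1\lambda\,(t+t^{1-n/p}\varepsilon^\beta)\qquad(0<t\le\tfrac14).\tag{2.2}$$

*Proof.* Scale to $r=\lambda=1$. We have $|G(x,\xi)-G(x_0,\xi)|\le CL|\xi|^{n-1}$. So the hypothesis of Lemma 2.1 holds with $C\varepsilon$ in place of $\varepsilon$. If $C\varepsilon\le1$, apply that lemma and (F1). Otherwise take $h=0$. ∎

### Bad balls

Fix the exponents
$$s=n-\tfrac43,\qquad d=n-\tfrac76,\qquad \alpha=\frac d{n-1},\qquad q=\frac{n-1}s.$$
They satisfy
$$0<s<d<n-1,\qquad \tfrac{n-1}{n}<\alpha<1,\qquad q>1.$$
Fix $\theta\in(0,\frac1{16}]$ with $4C_1\theta\le\frac12\theta^\alpha$. A ball $B\subset U$ is **bad** if
$$A(\theta B)>\theta^\alpha A(B).$$
For open $V\subset U$ define
$$P(V)=\sup\Big\{\sum_iA(Q_i)^s:\ \{Q_i\}\text{ a finite family of disjoint bad balls contained in }V\Big\}.$$
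The empty family is allowed. The set function $P$ is monotone, and it is superadditive on disjoint open sets. It is invariant under rescaling of the domain and homogeneous of degree $s$ in $u$. Directly from the definitions, every ball $B\subset U$ satisfies
$$A(\theta B)\le\max\{\theta^\alpha A(B),\,P(B)^{1/s}\}.\tag{2.3}$$

**Lemma 2.3.** *There is $\varepsilon_1$ such that, for every bad ball $B$ of radius $r$ with $Lr\le\varepsilon_1$, some ball $B'$ with $2B'\subset B$ satisfies $D(B')\ge\varepsilon_1A(B)^{n-1}$.*

*Proof.* Choose $B(y,\rho)\subset\theta B$ with $a(B(y,\rho))>\theta^\alpha A(B)$. Let $B'=B(y,\rho/(4\theta))$, so that $2B'\subset B$. Apply (2.2) on $B'$ with $\lambda=A(B)$ and $t=4\theta$. By the choice of $\theta$, we get $A(B)^{1-n}D(B')+Lr\ge c$. Take $\varepsilon_1=c/2$. ∎

## 3. The packing estimate

The growth condition alone gives $D(B)\le C\Lambda E(B)$. Orthogonality yields an additional small factor.

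**Proposition 3.1.** *There is $\varepsilon_2$ such that, if $2B\subset U$ and $A=A(2B)$ satisfies $\Lambda A\le\varepsilon_2$, then*
$$D(B)\le C(\Lambda A)^{1/3}\big(\Lambda E(2B)+A^{n-1}\big).$$

*Proof.* Scale so that $\Lambda=1$ and $B=B_1$. We may assume $A>0$. Put
$$\delta=A^{1/3},\qquad R=E(B_2)+A^{n-1},\qquad \mu=A+\mathcal M(1_{B_2}|\nabla u|).$$
Then $\|\mu\|_{L^p(B_1)}\le CA$ and $\int_{B_1}\mu^n\le CR$. We must show that $D(B_1)\le C\delta R$.

*Step 1: construction of a unit vector field.* For $x\in B_1$ and $0<t\le1$, let $\bar u(x,t)$ be the mollification of $u$ at scale $t$. Then
$$|\nabla_{x,t}\bar u|\le C\langle|\nabla u|\rangle_{B(x,t)}\le Cb(x,t),\qquad\text{where } b(x,t)=\min\{\mu(x),A/t\}.$$
With $t_0=A/\mu(x)\le1$, we have
$$\int_0^tb(x,t')\,dt'\le A\big(1+\log^+(t/t_0)\big).\tag{3.1}$$

Fix a unit vector $e\in\mathbb R^m$ and write $\Pi(y)=I-y\otimes y$. For each $x$, solve
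$$\partial_t\Phi=\delta^{-1}\Pi(\Phi)\,\partial_t\bar u,\qquad\Phi(x,1)=e.\tag{3.2}$$
The flow preserves the unit sphere. Hence $\Phi$ is defined and smooth on $B_1\times(0,1]$, and $|\Phi|=1$.

We show that (3.2) also holds approximately in the $x$-directions. Put
$$\Xi_i=\partial_i\Phi-\delta^{-1}\Pi(\Phi)\,\partial_i\bar u.$$
When we differentiate in $t$, the second derivatives of $\bar u$ cancel:
$$\partial_t\Xi_i=\delta^{-1}\big(\Pi'(\Phi)[\partial_i\Phi]\,\partial_t\bar u-\Pi'(\Phi)[\partial_t\Phi]\,\partial_i\bar u\big).$$
Consequently
$$|\partial_t\Xi|\le C\delta^{-1}b\,|\Xi|+C\delta^{-2}b^2,\qquad|\Xi(x,1)|\le CA/\delta.$$
Since $A/\delta=\delta^2$ is small, (3.1) gives
$$\exp\Big(C\delta^{-1}\int_0^tb\Big)\le2\max(1,t/t_0)^{1/2}.$$
Also $\int_0^1b^2\max(1,t/t_0)^{1/2}dt\le3A\mu$. Gronwall's inequality, run from $t=1$ downwards, therefore gives for all $t$
$$|\Xi(x,t)|\le C\frac A\delta\,t_0^{-1/2}+C\frac{A\mu}{\delta^2}=C\delta^2(\mu/A)^{1/2}+C\delta\mu.$$
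Since $|G|\le C\mu^{n-1}$ and $p>n-\frac12$, it follows that
$$\int_{B_1}|G|\,|\Xi(\cdot,t)|\le C\delta R.\tag{3.3}$$

*Step 2: $\Phi$ is close to $e$ outside a very small set.* By (3.1) and (3.2),
$$|\Phi-e|\le C\delta^2\big(1+\log(\mu/A)\big).$$
So $|\Phi-e|\le C\delta$ outside the set $S=\{x\in B_1:\mu>A\exp(1/\delta)\}$. On $S$ we use $|\Phi-e|\le2$ and
$$\int_S\mu^p\le C\big(A\exp(1/\delta)\big)^{p-n}R.$$
Since $R\ge A^{n-1}$ and $A=\delta^3\le1$, we obtain
$$\big\||G|\,|\Phi(\cdot,t)-e|\big\|_{L^{p/(n-1)}(B_1)}\le C\delta A^{n-1}+C\exp(-c/\delta)A^{-n}R\le C\delta R.\tag{3.4}$$

*Step 3: testing the equation.* Write $\Pi=\Pi(\Phi)$, which is an orthogonal projection. The condition $f\cdot\partial_iu=0$ reads
$$(f\cdot\Phi)(\Phi\cdot\partial_iu)=-f\cdot\Pi\,\partial_iu.$$
Hence $|f\cdot\Phi|\,|\nabla u|\le2|f|\,|\Pi\nabla u|$, and so
$$|f\cdot\Phi|\le2|\nabla u|^{n-1}|\Pi\nabla u|.$$
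On the other hand, $G:\Pi\nabla u\ge c|\nabla u|^{n-2}|\Pi\nabla u|^2$. Young's inequality gives
$$f\cdot\Phi-\delta^{-1}G:\Pi\nabla u\le C\delta|\nabla u|^n.\tag{3.5}$$

Let $\eta\ge0$ be a Lipschitz function with compact support in $B_1$ and $\|\nabla\eta\|_\ell\le1$. Test the equation with $\eta\,\Phi(\cdot,t)$. By (3.3) and (3.5),
$$\int\Phi\cdot G\nabla\eta=\int\eta\,(f\cdot\Phi-G:\nabla\Phi)\le C\delta R+\frac C\delta\int_{B_1}|G|\,|\nabla\bar u(\cdot,t)-\nabla u|.$$
The last integral tends to zero as $t\to0$. Using (3.4) to replace $\Phi$ by $e$ on the left, we get
$$\int\eta\,f\cdot e=\int e\cdot G\nabla\eta\le C\delta R.$$
This holds for every unit vector $e$. Splitting each component of a test function into its positive and negative parts gives $D(B_1)\le C\delta R$. ∎

**Corollary 3.2.** *There is $\varepsilon_3$ such that, if $U$ has radius $r$ and $\Lambda A(U)+Lr\le\varepsilon_3$, then*
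$$P(V)\le C\Lambda^{4/3}E(V)\qquad\text{for all open }V\subset U.$$

*Proof.* Let $Q$ be a bad ball and $A=A(Q)$. Lemma 2.3 and Proposition 3.1 give
$$\varepsilon_1A^{n-1}\le C(\Lambda A)^{1/3}\big(\Lambda E(Q)+A^{n-1}\big).$$
Absorbing the last term yields $A^s\le C\Lambda^{4/3}E(Q)$. Now sum over a disjoint family. ∎

## 4. Estimates in terms of $P$

The right-hand side of Corollary 3.2 need not stay bounded under the blow-ups we perform. We therefore need estimates that involve only $A$ and $P$.

**Lemma 4.1.** *Let $B\subset U$, $A(B)\le\lambda$ and $0\le\rho<1$. Suppose that $P(tB)\le(\lambda t^\alpha)^s$ for $\rho<t\le1$. Then $A(tB)\le C\lambda t^\alpha$ for $\rho<t\le1$.*

*Proof.* By (2.3) and induction, $A(\theta^jB)\le\lambda\theta^{(j-1)\alpha}$ whenever $\theta^j>\rho$. Given $t$, choose $j$ with $\theta^{j+1}<t\le\theta^j$. ∎

**Lemma 4.2 (excision).** *Let $Q_i$ be at most countably many balls, of radii $\varrho_i$, with $10Q_i\subset U$. Suppose that $\sum\varrho_i^{n-1}<\infty$ and $\sum a(10Q_i)^{n-1}<\infty$. Then there is $\zeta\in W^{1,1}(U,[0,1])$, equal to $0$ on $\bigcup5Q_i$ and to $1$ outside $\bigcup10Q_i$, such that*
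$$|\nabla\zeta|\le C\sum\varrho_i^{-1}1_{10Q_i},\qquad\int|G||\nabla\zeta|\le C\sum a(10Q_i)^{n-1}.$$
*Moreover, for all compactly supported $\varphi\in W^{1,n}\cap L^\infty$,*
$$\int\zeta\,G:\nabla\varphi=\int(\zeta f-G\nabla\zeta)\cdot\varphi.\tag{4.1}$$

*Proof.* Take $\eta_i\in C_c^\infty(10Q_i,[0,1])$ with $\eta_i=1$ on $5Q_i$ and $|\nabla\eta_i|\le C/\varrho_i$. Let $\zeta_N=\prod_{i\le N}(1-\eta_i)$ and $\zeta=\lim\zeta_N$. Hölder's inequality gives $\int|G||\nabla\eta_i|\le Ca(10Q_i)^{n-1}$, so $(1+|G|)\sum|\nabla\eta_i|$ is integrable. The gradients $\nabla\zeta_N$ converge a.e. and are dominated by $\sum|\nabla\eta_i|$. Test the equation with $\zeta_N\varphi$ and pass to the limit. ∎

The set $\{\zeta>0\}$ may have empty interior. We will use two standard facts: $\nabla\zeta=0$ a.e. on $\{\zeta=0\}$, and two Sobolev maps have equal gradients a.e. on the set where they agree.

**Lemma 4.3.** *There is $\varepsilon_4\le1$ such that the following holds. If $4B\subset U$ and $\lambda=A(4B)+100P(4B)^{1/s}$ satisfies $\Lambda\lambda\le\varepsilon_4$, then*
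$$D(B)\le C\Lambda\lambda^n+CP(4B)^q.$$

*Proof.* Assume $B=B_1$ and $\lambda>0$, and write $P_0=P(B_4)$. For $x\in B_2$ let
$$\rho(x)=\sup\{t\in(0,1]:P(B(x,t))>(\lambda t^\alpha)^s\},\qquad\sup\emptyset=0.$$
Then $\rho(x)\le1/100$. If $\rho(x)>0$, monotonicity of $P$ gives $P(B(x,\rho(x)))\ge(\lambda\rho(x)^\alpha)^s$.

By Vitali's covering lemma there are disjoint balls $Q_i=B(x_i,\rho_i)$, with $\rho_i=\rho(x_i)>0$, such that the balls $5Q_i$ cover $\{\rho>0\}$. Superadditivity gives $\sum(\lambda\rho_i^\alpha)^s\le P_0$, and Lemma 4.1 gives $a(10Q_i)\le C\lambda\rho_i^\alpha$. Hence $\sum\rho_i^{n-1}<\infty$ and $\sum a(10Q_i)^s\le CP_0$. Since $s<n-1<p<n$, Lemma 4.2 provides $\zeta$ with
$$\int|G||\nabla\zeta|\le CP_0^q,\qquad\int(1-\zeta)|\nabla u|^p\le C\sum a(10Q_i)^p\le CP_0^{p/s}.\tag{4.2}$$

Let $x\in B_2$ be a Lebesgue point of $u$ with $\zeta(x)>0$. Then $\rho(x)=0$, so $a(B(x,t))\le C\lambda t^\alpha$ for all $t\le1$. Summing Poincaré's inequality over dyadic scales gives $|u(x)-\langle u\rangle_{B_4}|\le C_2\lambda$.

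Let $w$ be the nearest-point projection of $u-\langle u\rangle_{B_4}$ onto the closed ball of radius $C_2\lambda$ in $\mathbb R^m$. Then $\nabla w=\nabla u$ a.e. on $B_2\cap\{\zeta>0\}$. Take $\eta\in C_c^\infty(B_2,[0,1])$ with $\eta=1$ on $B_1$, and put $\varphi=\eta w$ in (4.1). This gives
$$\int\eta\zeta|\nabla u|^n\le C\lambda\Big(\Lambda\int\eta\zeta|\nabla u|^n+P_0^q+A(B_4)^{n-1}\Big).$$
If $\varepsilon_4$ is small, we conclude that $\int_{B_1}\zeta|\nabla u|^n\le C\lambda^n$.

Finally, let $\varphi$ be a test function in the definition of $D(B_1)$. By (4.1),
$$\int f\cdot\varphi=\int(1-\zeta)G:\nabla\varphi+\int(\zeta f-G\nabla\zeta)\cdot\varphi.$$
By Hölder's inequality and (4.2), the right-hand side is at most $CP_0^q+C\Lambda\lambda^n$ in absolute value. ∎

**Lemma 4.4.** *There is $\sigma=\sigma(n,m)>0$ with the following property. Let $B\subset U$ have radius $r$, and let $\lambda>0$. Suppose that $A(B)\le\lambda$, $\Lambda\lambda\le\varepsilon_4/101$, $Lr\le1$, and*
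$$P(tB)\le\lambda^st^d\qquad(0<t\le1).$$
*Then, for $0<t\le1$,*
$$\langle|\nabla u|^p\rangle_{tB}^{1/p}\le\frac{C\lambda}r,\qquad\big\langle|\nabla u-\langle\nabla u\rangle_{tB}|^p\big\rangle_{tB}^{1/p}\le\frac{C\lambda}r\,t^\sigma.$$

*Proof.* Scale so that $B=B_1$ and $\lambda=1$. Lemma 4.1 gives $A(B_t)\le Ct^\alpha$. Both $\alpha n$ and $dq$ exceed $n-1$. So Lemma 4.3 gives, for some $b=b(n)\in(0,1]$,
$$D(B_t)\le C(t^{\alpha n}+t^{dq})\le Ct^{n-1+b}\qquad(t\le\tfrac14).$$
Define
$$S(t)=1+\sup_{t\le t'\le1}\frac{a(B_{t'})}{t'},\qquad\Psi(t)=\big\langle|\nabla u-\langle\nabla u\rangle_{B_t}|^p\big\rangle_{B_t}^{1/p}.$$
The function $S$ is nonincreasing, and $S(t)\le1+1/t$.

Apply Corollary 2.2 on $B_t$, with $tS(t)$ in the role of $\lambda$. The corresponding $\varepsilon$ is at most $Ct^b$. Hence, for $\rho\le t/4$,
$$\Psi(\rho)\le CS(t)\big((\rho/t)^\beta+(t/\rho)^{n/p}t^{b\beta}\big).$$
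Choose $t$ so that $\rho=t^{1+b\beta/4}$, and recall that $n/p\le2$. With $\sigma=b\beta^2/8$ we obtain
$$\Psi(\rho)\le CS(\rho)\rho^\sigma\qquad\text{for }\rho\le\rho_0(n,m).\tag{4.3}$$

Let $\rho\le\rho_1\le\rho_0$. Using (4.3) to compare the means of $\nabla u$ at successive dyadic scales, we find
$$S(\rho)\le CS(\rho_1)+C\rho_1^\sigma S(\rho).$$
Fix $\rho_1$ so that $C\rho_1^\sigma\le\frac12$. Then $S\le C$ on $(0,1]$. Together with (4.3), this proves both estimates. ∎

The second use of orthogonality concerns the stress-energy tensor
$$T_{ij}=\partial_iu\cdot G_j-W(x,\nabla u)\,\delta_{ij}.$$
It is trace-free, because $G:\nabla u=nW$. We do not know in advance that $u$ is stationary. The next lemma is a substitute.

**Lemma 4.5.** *Let $\zeta$ be as in Lemma 4.2 and let $V\Subset U$ be open. Suppose that $u$ agrees a.e. on $V\cap\{\zeta>0\}$ with a Lipschitz map $w:\mathbb R^n\to\mathbb R^m$. Then, for all $X\in C_c^\infty(V,\mathbb R^n)$,*
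$$\Big|\int\zeta\,T_{ij}\,\partial_jX^i\Big|\le C\int_{\{\zeta>0\}}(|\nabla\zeta|+L)\,|\nabla u|^n|X|.$$

*Proof.* For small $|t|$, set $w_t=w\circ(\mathrm{id}+tX)$ and $I(t)=\int_V\zeta\,W(x,\nabla w_t)$. Convexity and (4.1) give
$$I(t)-I(0)\ge\int\zeta\,G:\nabla(w_t-w)=\int(\zeta f-G\nabla\zeta)\cdot(w_t-w).\tag{4.4}$$

The quotients $(w_t-w)/t$ are bounded and converge a.e. to $X^i\partial_iw$. Also $\zeta f-G\nabla\zeta$ is integrable and vanishes a.e. on $\{\zeta=0\}$. Since $f\cdot\partial_iu=0$, the derivative at $t=0$ of the right-hand side of (4.4) is
$$-\int\partial_j\zeta\,(G_j\cdot\partial_iu)\,X^i.$$

In $I(t)$, change variables by $\psi_t=(\mathrm{id}+tX)^{-1}$:
$$I(t)=\int_V(\zeta\circ\psi_t)\;W\big(\psi_t,\ \nabla w+t\,\nabla w\,(\nabla X\circ\psi_t)\big)\,\det\nabla\psi_t.$$
Since $\zeta\in W^{1,1}$, we have $(\zeta\circ\psi_t-\zeta)/t\to-X\cdot\nabla\zeta$ in $L^1$. The other factors are bounded, and their difference quotients are bounded and converge a.e. Hence $I'(0)$ exists, and
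$$I'(0)=\int\zeta\,T_{ij}\partial_jX^i-\int(W\nabla\zeta+\zeta\,\partial_xW)\cdot X.$$

Since (4.4) holds for both signs of $t$, the two derivatives are equal. The lemma follows from $|\partial_xW|\le CL|\nabla u|^n$. ∎

## 5. Blow-up limits carry no charge

A sequence of $(\Lambda_k,L_k)$-solutions $u_k$ on a fixed ball $U$ is **admissible** if
$$\Lambda_k\to0,\qquad L_k\to0,\qquad\|\gamma_k-I\|_\infty\to0,\qquad\sup_k\big(A_k(U)+P_k(U)\big)<\infty.$$
Here a subscript $k$ refers to $u_k$. No uniform bound on the energy is assumed.

The fields $G_k$ are bounded in $L^{p/(n-1)}$. So the $f_k$ are bounded in the dual of $W_0^{1,\ell}(U)$, and a subsequence converges in the sense of distributions. Our aim is to show that every such limit is zero.

**Lemma 5.1.** *Let $(u_k)$ be admissible, with $f_k\to\nu$ in distributions. Put*
$$P_\infty(V)=\liminf_kP_k(V),\qquad\pi(x)=\lim_{r\to0}P_\infty(B(x,r)).$$
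*Then $\sum_x\pi(x)\le P_\infty(U)$, and*
$$\nu=\sum_xc_x\delta_x\qquad\text{with}\qquad|c_x|\le C\pi(x)^q.\tag{5.1}$$
*If $\nu=0$, then $D_k(B)\to0$ for every ball $B\Subset U$.*

*Proof.* The set function $P_\infty$ is monotone and superadditive. This gives the first assertion.

Let $Z\subset V\subset U$, with $Z$ compact and $V$ open. For small $r$, take a partition of unity near $Z$, with gradients bounded by $C/r$, subordinate to finitely many balls $Q_i$ of radius $r$ that meet $Z$. We arrange that the balls $4Q_i$ lie in $V$ and split into $C$ disjoint families. Then $\sum_iP_k(4Q_i)\le CP_k(V)$, and the same holds for $P_\infty$. For $\varphi\in W^{1,\ell}$ supported in $Z$, Lemma 4.3 gives
$$\Big|\int f_k\cdot\varphi\Big|\le C\Big(\sum_iP_k(4Q_i)^q+o(1)\Big)\big(\|\varphi\|_\infty+r^{1-n/\ell}\|\nabla\varphi\|_\ell\big).\tag{5.2}$$
Here $o(1)\to0$ as $k\to\infty$ with $r$ fixed, uniformly in $\varphi$.

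For a fixed smooth $\varphi$ we can pass to the limit in each piece of the partition separately. So (5.2) also holds with $\nu$ and $P_\infty$ in place of $f_k$ and $P_k$. By compactness of $Z$,
$$\limsup_{r\to0}\,\max_iP_\infty(4Q_i)\le\sup_Z\pi.$$
Letting $r\to0$, we find that $\nu$ is a measure with
$$|\nu|(V)\le CP_\infty(V)\,\big(\sup_V\pi\big)^{q-1}.$$
For $\eta>0$ the set $\{\pi\ge\eta\}$ is finite. Taking $V$ to be its complement and letting $\eta\to0$ shows that $\nu$ is purely atomic. Shrinking $V$ to a point gives (5.1).

Now suppose that $\nu=0$. Let $\varphi_k$ be test functions that attain $D_k(B)$ up to $1/k$. Since $\ell>n$, every subsequence has a further subsequence that converges uniformly to some $\varphi\in W_0^{1,\ell}(B)$. We have $\int f_k\cdot\varphi\to0$. Apply (5.2) to $\varphi_k-\varphi$, let $k\to\infty$, and then let $r\to0$. This gives $\int f_k\cdot(\varphi_k-\varphi)\to0$. Hence $D_k(B)\to0$. ∎

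Fix a radial function $\chi\in C_c^\infty(B_2,[0,1])$ with $\chi=1$ on $B_1$, and put $\chi_t=\chi(\cdot/t)$. Note that
$$\int|x|^{-n}\,x\cdot\nabla\chi_t=-|S^{n-1}|.\tag{5.3}$$

**Lemma 5.2.** *Let $v\in C^1(\mathbb R^n\setminus\{0\},\mathbb R^m)$ satisfy $\operatorname{div}(|\nabla v|^{n-2}\nabla v)=0$ and $|\nabla v|\le C'/|x|$ for some constant $C'$. Then $v=b\log|x|+\mathrm{const}$ for some $b\in\mathbb R^m$.*

*Proof.* The vector $\int|\nabla v|^{n-2}\nabla v\,\nabla\chi_t$ does not depend on $t$. By (5.3), we can choose $b$ so that $v_0=b\log|x|$ gives the same vector. Put
$$w=v-v_0,\qquad Z=|\nabla v|^{n-2}\nabla v-|\nabla v_0|^{n-2}\nabla v_0.$$
Then $Z$ is divergence-free away from $0$, and $\int Z\nabla\chi_t=0$ for all $t$. So in $\int w\cdot Z\nabla\chi_t$ we may subtract from $w$ its mean over $B_{2t}\setminus B_t$. Poincaré's inequality then gives
$$\Big|\int w\cdot Z\nabla\chi_t\Big|\le C''\|\nabla w\|_{L^n(B_{2t}\setminus B_t)},$$
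with $C''$ independent of $t$. Testing with $(\chi_R-\chi_r)w$, where $R>2r$, yields
$$c\int_{B_R\setminus B_{2r}}|\nabla w|^n\le C''\big(\|\nabla w\|_{L^n(B_{2r}\setminus B_r)}+\|\nabla w\|_{L^n(B_{2R}\setminus B_R)}\big).$$
The right-hand side is bounded, so $\nabla w\in L^n(\mathbb R^n)$. The right-hand side therefore tends to zero as $r\to0$ and $R\to\infty$. Thus $\nabla w=0$. ∎

**Proposition 5.3.** *For every admissible sequence on $U$ and every ball $B\Subset U$, we have $D_k(B)\to0$.*

*Proof.* Let $K$ be the least constant such that $|c_x|\le K\pi(x)^q$ for all points $x$ and all admissible sequences, on any ball, for which $f_k$ converges. By Lemma 5.1, $K$ is finite and it suffices to prove $K=0$. Suppose that $K>0$. We pass to subsequences without relabelling.

*Step 1: an extremal sequence.* Let $\eta>0$ be small. Choose a sequence and a point, which we take to be the origin, such that $\pi(0)>0$ and $|c_0|>(K-\eta)\pi(0)^q$. After multiplying the $u_k$ by a constant, $\pi(0)=1$.

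Choose $r\le1$ so that $|\nu|(B_r\setminus\{0\})<\eta$ and, along a subsequence, $P_k(B_r)<1+\eta$. Iterating (2.3), we find $j$ such that for all $k$
$$A_k(\theta^jB_r)\le\max\{\theta^{j\alpha}A_k(U),(1+\eta)^{1/s}\}\le2.$$
Rescale $\theta^jB_r$ to $B_2$. Now let $\eta\to0$ and take a diagonal sequence. This is possible because weak convergence is metrizable on bounded subsets of the dual of $W_0^{1,\ell}$. We obtain an admissible sequence on $B_2$ with
$$A_k(B_2)\le2,\qquad\limsup_kP_k(B_2)\le1,\qquad f_k\to c^+\delta_0,\qquad|c^+|=K.$$
By the definition of $K$, this sequence has $\pi(0)\ge1$. Hence $P_k(B_r)\to1$ for every $r\in(0,2]$.

*Step 2: the scale at which $P$ splits.* Fix $\tau>0$ with $(2\tau)^{1/d}\le1/100$. No constant $C$ below depends on $\tau$.

Let $r_k^*$ be the infimum of the radii of the balls $B\subset B_2$ with $P_k(B)\ge1-\tau$. By Step 1, $r_k^*\to0$. For each large $k$ we have $r_k^*>0$, by Corollary 3.2 and the absolute continuity of $\int|\nabla u_k|^n$.

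Choose such a ball $B(x_k,r_k)$ with $r_k\le2r_k^*$. By superadditivity, it meets any given $B_r$ once $k$ is large. So $x_k\to0$. Translate $x_k$ to the origin and restrict to $B_1$. We still have $A_k(B_1)\le2$, $f_k\to c^+\delta_0$, and $P_k(B_r)\to1$ for $0<r\le1$. In addition, for large $k$,
$$P_k(B_1\setminus\overline{B_{r_k}})\le2\tau,\qquad P_k(B)<1-\tau\ \text{ for all balls }B\subset B_1\text{ of radius}<r_k/2.\tag{5.4}$$

The maps $u_k(r_k\,\cdot)$ form an admissible sequence on every ball. Along a subsequence, their right-hand sides converge to a distribution $\tilde\nu$ on $\mathbb R^n$. The corresponding function $\tilde\pi$ satisfies $\sum\tilde\pi\le1$, and $\tilde\pi\le1-\tau$ by (5.4). By Lemma 5.1 and the definition of $K$, $\tilde\nu$ is a finite measure, and $c^-:=\tilde\nu(\mathbb R^n)$ satisfies
$$|c^-|\le K\sum_x\tilde\pi(x)^q\le K(1-\tau)^{q-1}.\tag{5.5}$$

*Step 3: the two ends of the neck.* We claim that there are scales $t_k^\pm$ with $r_k\ll t_k^-\ll t_k^+\ll1$ such that
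$$\int f_k\,\chi_{t_k^\pm}\to c^\pm,\qquad P_k\big(\{t_k^\pm/R<|x|<Rt_k^\pm\}\big)\to0\quad\text{for every }R>1.\tag{5.6}$$

We may assume that $\Gamma_j=\lim_kP_k(B_{jr_k})$ exists for every integer $j\ge1$. The sequence $\Gamma_j$ is nondecreasing and bounded. For fixed $j$, superadditivity gives
$$P_k(B_1\setminus\overline{B_{1/j^2}})\to0,\qquad\limsup_kP_k(B_{j^3r_k}\setminus\overline{B_{jr_k}})\le\Gamma_{j^3}-\Gamma_j.$$
For fixed $j\ge2$ we also have $\int f_k\chi_{1/j}\to c^+$ and $\int f_k\chi_{j^2r_k}\to\int\chi_{j^2}\,d\tilde\nu$. So the claim holds with $t_k^+=1/j_k$ and $t_k^-=j_k^2r_k$, provided $j_k\to\infty$ slowly enough.

Let $v_k^\pm=u_k(t_k^\pm\,\cdot)$. By (5.6) and Lemma 4.3, the quantity $D(B)$ for $v_k^\pm$ tends to zero whenever $4B\Subset\mathbb R^n\setminus\{0\}$. Apply Corollary 2.2 with $\lambda=2$ on the balls $B(x,|x|/5)$, and then the Arzelà–Ascoli theorem. Along a subsequence,
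$$\nabla v_k^\pm\to\nabla v^\pm\quad\text{in }L^p_{\rm loc}(\mathbb R^n\setminus\{0\}),$$
where $v^\pm$ satisfies the hypotheses of Lemma 5.2. Thus $v^\pm=b^\pm\log|x|+\mathrm{const}$.

Since $p>n-1$, we can pass to the limit in $\int f_k\chi_{t_k^\pm}=\int G_k\nabla\chi_{t_k^\pm}$. By (5.3),
$$|c^\pm|=|S^{n-1}|\,|b^\pm|^{n-1}.\tag{5.7}$$

*Step 4: excision along the neck.* Fix a large $k$, and let $V=\{t_k^-/2<|x|<4t_k^+\}$. For $x\in V$, the ball $B^x=B(x,|x|/2)$ lies in $B_1\setminus\overline{B_{r_k}}$. Define
$$\rho(x)=\sup\{t\in(0,1]:P_k(tB^x)>t^d\},\qquad\sup\emptyset=0.$$
By (5.4), $\rho(x)\le1/100$.

Vitali's lemma gives disjoint balls $Q_i=\rho_iB^{x_i}$, with $\rho_i=\rho(x_i)>0$, such that the balls $5Q_i$ cover $\{\rho>0\}$. As in Lemma 4.3, $\rho_i^d\le P_k(Q_i)$. Therefore
$$\sum\rho_i^d\le2\tau.$$
Lemma 4.1 gives $a_k(10Q_i)^{n-1}\le C\rho_i^{\alpha(n-1)}=C\rho_i^d$. So Lemma 4.2 provides a cut-off function $\zeta_k$. On $10Q_i$, $|x|$ is comparable to $|x_i|$. Hence
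$$\int|\nabla\zeta_k|\,|x|^{1-n}\le C\sum\rho_i^{n-1}\le C\tau^{(n-1)/d}.\tag{5.8}$$

If $10Q_i$ meets the annulus $\{t_k^\pm\le|x|\le2t_k^\pm\}$, then $Q_i\subset\{t_k^\pm/4<|x|<4t_k^\pm\}$. By (5.6), the sum of $\rho_i^d$ over these $i$ tends to zero. Since $\rho_i^n\le\rho_i^d$, it follows that
$$\zeta_k(t_k^\pm\,\cdot)\to1\quad\text{in measure on }B_2\setminus B_1.\tag{5.9}$$

If $x\in V$ and $\zeta_k(x)>0$, then $\rho(x)=0$. Lemma 4.4 with $\lambda=2$ then gives $\langle|\nabla u_k|\rangle_{B(x,t)}\le C/|x|$ for all $t\le|x|/2$. In particular,
$$|\nabla u_k|\le C/|x|\quad\text{a.e. on }V\cap\{\zeta_k>0\}.\tag{5.10}$$

Let $x,y\in V\cap\{\zeta_k>0\}$ be Lebesgue points of $u_k$ with $|x-y|\le|x|/10$. Summing Poincaré's inequality over dyadic scales gives $|u_k(x)-u_k(y)|\le C|x-y|/|x|$. The set $V$ is bounded and has positive distance from $0$. So $u_k$ is bounded and Lipschitz on the set of these Lebesgue points, with constants that may depend on $k$. It therefore has a Lipschitz extension to $\mathbb R^n$, and Lemma 4.5 applies.

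*Step 5: the Pohozaev identity.* Use Lemma 4.5 with $X=(\chi_{t_k^+}-\chi_{t_k^-})\,x$. Let $T^k$ be the stress-energy tensor of $u_k$, and put
$$J_k^\pm=\int\zeta_k\,T^k_{ij}\,x^i\,\partial_j\chi_{t_k^\pm}.$$
Since $T^k$ is trace-free, (5.8) and (5.10) give
$$|J_k^+-J_k^-|\le C\int_{B_1}(|\nabla\zeta_k|+L_k)|x|^{1-n}\le C\tau^{(n-1)/d}+CL_k.\tag{5.11}$$

Rescale the integral $J_k^\pm$ by $t_k^\pm$. The integrands are then supported in $B_2\setminus B_1$. They are uniformly bounded by (5.10), and they converge in measure by Step 3 and (5.9). For the map $b\log|x|$ and $\gamma=I$, one has $T_{ij}x^i=\frac{n-1}n|b|^n|x|^{-n}x^j$. So (5.3) gives
$$J_k^\pm\to-\tfrac{n-1}n\,|S^{n-1}|\,|b^\pm|^n.$$
By (5.7) and (5.11),
$$|c^+|^{\frac n{n-1}}-|c^-|^{\frac n{n-1}}\le C\tau^{(n-1)/d}.$$
Inserting $|c^+|=K$ and (5.5), we obtain
$$K^{\frac n{n-1}}\Big(1-(1-\tau)^{\frac{n(q-1)}{n-1}}\Big)\le C\tau^{(n-1)/d}.$$
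This holds for all small $\tau>0$. Divide by $\tau$ and let $\tau\to0$. Since $q>1$ and $d<n-1$, we get $K=0$, a contradiction. ∎

## 6. Regularity

**Theorem 6.1.** *There is $\varepsilon_0=\varepsilon_0(n,m)>0$ with the following property. If $u$ is a $(\Lambda,L)$-solution on $B_1$ and*
$$\Lambda A(B_1)+L+\|\gamma-I\|_\infty\le\varepsilon_0,$$
*then $u\in C^{1,\sigma}(B_{1/2})$, and*
$$\|\nabla u\|_{C^{0,\sigma}(B_{1/2})}\le CA(B_1)\le C\|\nabla u\|_{L^n(B_1)}.$$

*Proof.* We first show that there are no bad balls if $\varepsilon_0$ is small. Suppose not. Then there are solutions $u_k$ that satisfy the hypothesis with $\varepsilon_0=1/k$, and each of them has a bad ball. For large $k$, Corollary 3.2 gives $0<P_k(B_1)<\infty$. For each such $k$, choose finitely many disjoint bad balls $Q_i$ with
$$\sum_iA_k(Q_i)^s\ge\tfrac12P_k(B_1)\ge\tfrac12\sum_iP_k(Q_i).$$
One of these balls, call it $Q$, satisfies $P_k(Q)\le2A_k(Q)^s$. By Lemma 2.3, there is a ball $B'$ with $2B'\subset Q$ and $D_k(B')\ge\varepsilon_1A_k(Q)^{n-1}$.

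Rescale $B'$ to $B_1$ and divide $u_k$ by $A_k(Q)>0$. The new growth constants are $\Lambda_kA_k(Q)\le1/k$. The new maps satisfy
$$A_k(B_2)\le1,\qquad P_k(B_2)\le2,\qquad D_k(B_1)\ge\varepsilon_1.$$
They form an admissible sequence on $B_2$. This contradicts Proposition 5.3.

Thus $P\equiv0$. We may assume $A(B_1)>0$ and $\varepsilon_0\le\varepsilon_4/101$. Lemma 4.4 then applies to $B(x,\frac12)$ for every $x\in B_{1/2}$, with $\lambda=A(B_1)$. Campanato's characterization of Hölder spaces [Gi, Ch. 2] gives the estimate. ∎

**Proof of Theorem 1.** Near a given point, choose coordinates with $g(0)=I$, and put $\gamma=(\det g)^{1/n}g^{-1}$. The equation becomes
$$-\operatorname{div}G(x,\nabla u)=\sqrt{\det g}\,f.$$
So on a small ball $u$ is a $(\Lambda',L)$-solution, for some constants $\Lambda'$ and $L$. As $r\to0$,
$$\Lambda'A(B_r)+Lr+\|\gamma-I\|_{L^\infty(B_r)}\le C\Lambda'\|\nabla u\|_{L^n(B_r)}+CLr\to0.$$
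Hence Theorem 6.1 applies to $u(r\,\cdot)$ for small $r$. ∎
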